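\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb,theorem,natbib,geometry}
\theorembodyfont{\rmfamily}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\one}{\mathbf{1}}

\title{Min Sum Ordering without a Density Oracle:\\ A Tight 4-Approximation for Generalized Min Sum Set Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Happach, Hellerstein and Lidbetter showed that an $\alpha$-approximation for a maximum density problem gives a $4\alpha$-approximation for the Min Sum Ordering Problem (MSOP). We remove the density oracle, and with it the factor $\alpha$, when the elements have unit cost and the weight function is a sum of a submodular function, a supermodular function and any number of threshold functions. In particular, we obtain a deterministic polynomial time $4$-approximation algorithm for Generalized Min Sum Set Cover. The best previous ratio was $4.509$, and $4$ is optimal unless $\mathrm{P}=\mathrm{NP}$. We also show that some restriction on the weight function is necessary: in the oracle model, no algorithm improves on $4\alpha$, for any $\alpha\ge1$.
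\end{abstract}

\section{Introduction}

In many sequencing problems, items are presented one at a time to a population of users, and the aim is to satisfy the average user early. A search engine that ranks its results is a standard example. If each user needs a single relevant result, the problem is \emph{Min Sum Set Cover} (MSSC). If some users need several, it is \emph{Generalized Min Sum Set Cover} (GMSSC), introduced by \cite{AGY}. The approximability of MSSC was settled by \cite{FLT}: the greedy algorithm is a $4$-approximation, and every smaller constant is NP-hard to achieve. That of GMSSC has remained open.

\cite{HHL} placed these problems in a common framework, the \emph{Min Sum Ordering Problem} (MSOP). An instance consists of a set $V$ of $n$ elements, a family $\mathcal F\subseteq 2^V$ containing $\emptyset$ and $V$, and non-decreasing \emph{cost} and \emph{weight} functions $f$ and $g$ that vanish on $\emptyset$. The goal is to find a chain $\emptyset=S_0\subset S_1\subset\dots\subset S_m=V$ in $\mathcal F$, of any length, that minimizes
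\[
\sum_{j=1}^m f(S_j)\,\bigl(g(S_j)-g(S_{j-1})\bigr).
\]
Given $S$, the \emph{maximum density problem} asks for a set $T\supset S$ in $\mathcal F$ that maximizes $(g(T)-g(S))/(f(T)-f(S))$. A chain is \emph{$\alpha$-greedy} if each of its steps solves this problem to within a factor $\alpha$. Their main result is the following.

\begin{theorem}[\citealp{HHL}]\label{thm:HHL}
If $f$ is subadditive and $\mathcal F$ is closed under union, then every $\alpha$-greedy chain is a $4\alpha$-approximation for MSOP.
\end{theorem}

The factor $\alpha$ is the weak point of this theorem, because exact solvability of the density problem is not preserved when weight functions are added. For unit costs, the density problem is easy if $g$ is submodular and also if $g$ is supermodular. For a sum of the two, taking the better of the two answers gives only $\alpha=2$, and hence a ratio of $8$. For GMSSC, which \cite{HHL} single out as a target for their framework, we will see that $4\alpha$ cannot be brought below $5.47$ unless $\mathrm P=\mathrm{NP}$.

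Our main result eliminates $\alpha$ in all of these cases. A \emph{threshold sum} is a function
\begin{equation}\label{eq:threshold}
S\mapsto\sum_{e\in\mathcal E}w_e\,\one\bigl[\,|S\cap e|\ge k_e\bigr],
\end{equation}
given explicitly by sets $e\subseteq V$, weights $w_e\ge0$ and integers $1\le k_e\le|e|$. Every sum of non-decreasing functions of the quantities $|S\cap e|$ that vanishes on $\emptyset$ has this form.

\begin{theorem}\label{thm:main}
Suppose $\mathcal F=2^V$, $f(S)=|S|$ and $g=g_1+g_2+g_3$, where $g_1$ is submodular, $g_2$ is supermodular and $g_3$ is a threshold sum. Suppose $g_1$ and $g_2$ are non-decreasing, vanish on $\emptyset$ and are given by value oracles. Then a randomized polynomial time algorithm finds a $4$-approximation for MSOP with probability at least $1-2^{-n}$.
\end{theorem}

GMSSC is the case $g_1=g_2=0$, and there no randomness is needed.

\begin{theorem}\label{thm:gmssc}
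There is a deterministic polynomial time $4$-approximation algorithm for GMSSC.
\end{theorem}

This improves on the ratios $4.642$ of \cite{BBFT} and $4.509$ of \cite{BZ}. Since MSSC is a special case, the constant in both theorems is optimal.

Theorem~\ref{thm:main} does not cover all the instances of Theorem~\ref{thm:HHL}. Our third result shows that no improvement of the ratio can do so, even for unit costs.

\begin{theorem}\label{thm:lower}
Let $\alpha\ge1$ and $\varepsilon>0$. Consider algorithms that make polynomially many calls to a value oracle for $g$ and to an $\alpha$-approximate maximum density oracle. No such algorithm, randomized or not, has expected ratio at most $4\alpha-\varepsilon$ on all instances with $\mathcal F=2^V$ and $f(S)=|S|$.
\end{theorem}

The proof of Theorem~\ref{thm:HHL}, like the histogram argument of \cite{FLT} on which it is based, compares the algorithm at remaining weight $R$ with the optimum at remaining weight $R/2$. We keep this comparison but replace the remaining weight by a \emph{potential}, which gives credit for partial progress and which can be added over the terms of $g$. From earlier work on GMSSC we take the knapsack cover relaxation \citep{CFLP,BGK}, independent $\alpha$-point rounding \citep{SW}, and the idea of sampling each element at a rate proportional to its cumulative fractional value \citep{BBFT}. We add two ingredients to the rounding. The fractional solution is read at a speed that depends on the weight still uncovered. Also, each element has a budget, and is bought outright as soon as what is left of the budget covers its price.

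In Section~\ref{sec:round} we show that any weight function with a potential can be rounded at a loss of $4$. In Section~\ref{sec:gmssc} we construct a potential for threshold functions, which is the main technical step, and prove Theorem~\ref{thm:gmssc}. In Section~\ref{sec:subsup} we prove Theorem~\ref{thm:main} and its dual version. Section~\ref{sec:limits} contains the lower bounds, and Section~\ref{sec:future} lists open questions.

\section{Approximating MSOP without a Density Oracle}\label{sec:round}

From now on $\mathcal F=2^V$ and $f(S)=|S|$, unless stated otherwise. Let $W=g(V)>0$, and let $u(S)=W-g(S)$ be the \emph{remaining weight}. Summation by parts shows that a chain costs $\sum_j(|S_j|-|S_{j-1}|)\,u(S_{j-1})$. It therefore suffices to consider permutations. A permutation with initial sets $S_0,\dots,S_n$ costs $\sum_{j<n}u(S_j)$, so $\OPT\le nW$.

\subsection{Potentials and Fractional Chains}

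For $z\in[0,1]^V$, let $S(z)$ be the random set that contains each $v$ independently with probability $z_v$. Put $U(z)=\E\,u(S(z))$ and $P(z)=\{v:z_v=1\}$. Given a direction $x\in[0,1]^V$, let $z(s)$ be obtained from $z$ by adding $sx_v$ to each coordinate $v\notin P(z)$. For a function $\Phi$, we write $D_x\Phi(z)$ for minus the right derivative of $\Phi(z(s))$ at $s=0$. We also write $x(A)=\sum_{v\in A}x_v$ and $t_+=\max\{t,0\}$.

A \emph{relaxation} of $u$ is a convex function $\bar u$ on $[0,1]^V$ with $\bar u(\one_T)\le u(T)$ for all $T\subseteq V$. A \emph{potential} for $(u,\bar u)$ is a function $\Phi$ on $[0,1]^V$, non-increasing in each coordinate, such that $\Phi(z(s))$ is continuous and right differentiable until a further coordinate reaches $1$, and such that the following hold.
\begin{enumerate}
\item[(P1)] $U(z)/n\le\Phi(z)\le U(z)$.
\item[(P2)] If $h>0$ and $x_v\le h(1-z_v)$ for all $v\notin P(z)$, then
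\[
D_x\Phi(z)\ \ge\ U(z)-\bar u(x)-\frac{U(z)}{4h}-(h-1)\Phi(z).
\]
\end{enumerate}
Both conditions are linear in $(u,\bar u,\Phi)$. A non-negative combination of weight functions with potentials therefore has a potential.

Let $\delta=1/(108n^2)$ and $\xi_i=(1-\delta)^iW/2$, and let $I$ be the least index with $\xi_I\le W/(16n^2)$. Note that $I$ is polynomial in $n$. Put $\omega_i=\delta\xi_i=\xi_i-\xi_{i+1}$ for $i<I$, and $\omega_I=\xi_I$. A \emph{fractional chain} is a sequence $x^0\le x^1\le\dots\le x^I$ in $[0,1]^V$ with $\bar u(x^i)\le\xi_i$ for all $i$. Its \emph{value} is $\val=\sum_i\omega_i\,x^i(V)$.

\begin{lemma}\label{lem:lp}
There is a fractional chain of value at most $\OPT-W/2$.
\end{lemma}
\textit{Proof.}
Let $S_0,\dots,S_n$ be the initial sets of an optimal permutation, and let $t(\xi)$ be the least $j$ with $u(S_j)\le\xi$. The function $t$ is non-increasing, it is at least $1$ on $[0,W)$, and $\int_0^Wt=\OPT$. Let $x^i$ be the indicator vector of $S_{t(\xi_i)}$. The value is $\sum_i\omega_it(\xi_i)\le\int_0^{W/2}t\le\OPT-W/2$. $\Box$

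\subsection{The Rounding Algorithm}

The algorithm raises a vector $z$ from $\mathbf 0$ to $\mathbf 1$. Let $c=4+1/(2n)$ and $\eta=\delta W/(4n)$. An \emph{estimate} at $z$ is an integer multiple $R$ of $\eta/2$ with $U(z)\le R\le U(z)+\eta$. Using estimates keeps all numbers of polynomial length. Given a fractional chain, start with $z=\mathbf 0$ and $i=0$, and repeat the following.
\begin{enumerate}
\item Compute an estimate $R$ at $z$. If $R\le W/(4n)$, raise all coordinates to $1$ and stop.
\item If some $v\notin P(z)$ satisfies $(1-z_v)R\le c\,\xi_ix^i_v$, then \emph{buy} $v$, that is, set $z_v=1$, and return to Step 1.
\item Otherwise, replace $z$ by $z(\tau)$, using the direction $x^i$ and $\tau=c\,\delta\xi_i/R$. Increase $i$ by one and return to Step 1.
\end{enumerate}
The algorithm never evaluates the potential, which serves only to show that it stops before the fractional chain runs out. The form of (P2) is explained by the limit of small steps, with $c=4$. There $\xi$ falls at rate $U/4$, and Step 2 enforces the hypothesis of (P2) with $h=U/(4\xi)$. Then (P2) gives $\frac{d}{ds}(\Phi-2\xi)\le(h-1)(\Phi-2\xi)$, so the inequality $\Phi\le2\xi$ is preserved. We now prove the discrete version.

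\begin{lemma}\label{lem:invariant}
If $(u,\bar u)$ has a potential $\Phi$, then $\Phi(z)\le2\xi_i$ throughout, and the algorithm stops with $i\le I$. For this it is enough that, along each execution of Step 3, (P2) holds with $\xi_i+(n+1)\delta R$ in place of $\bar u(x^i)$.
\end{lemma}
\textit{Proof.}
Initially $\Phi\le W=2\xi_0$, and buying does not increase $\Phi$. Consider Step 3, and write $x=x^i$, $\xi=\xi_i$ and $\xi'=(1-\delta)\xi$. Since Step 2 does not apply, $\tau x_v<\delta(1-z_v)$ for all $v\notin P(z)$. Hence $1-z_v(s)\ge(1-\delta)(1-z_v)$ for $0\le s\le\tau$. This has two consequences. First, $x_v\le h(1-z_v(s))$ for $v\notin P(z)$, where $h=R/(4\xi')$. Second,
\begin{equation}\label{eq:stable}
\Pr[S(z(s))=T]\ \ge\ (1-n\delta)\Pr[S(z)=T]\qquad\text{for all }T\subseteq V.
\end{equation}
As $R>W/(4n)$, we have $\eta<\delta R$, and so $(1-(n+1)\delta)R\le U(z(s))\le R$.

Suppose that $\Phi(z(\tau))>2\xi'$. Then $2\xi'<\Phi\le2\xi$ during the whole step, and in particular $\xi\le2\xi'<R$. At every point of the step, (P2) gives
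\begin{align*}
D_x\Phi&\ge(1-(n+1)\delta)R-\bigl(\xi+(n+1)\delta R\bigr)-\xi'+2\xi'-\frac{R}{2(1-\delta)}\\
&\ge\Bigl(\frac12-(2n+4)\delta\Bigr)R\ \ge\ \Bigl(\frac12-\frac1{18n}\Bigr)R\ \ge\ \frac{2R}{c}.
\end{align*}
So $\Phi$ falls by at least $2R\tau/c=2\delta\xi$, and $\Phi(z(\tau))\le2\xi'$. This contradiction proves the invariant.

If $i=I$, then $U\le n\Phi\le2n\xi_I\le W/(8n)$ by (P1), so Step 1 stops the algorithm. $\Box$

\medskip
Split the run into \emph{updates} $\mathbf 0=z^0\le z^1\le\dots\le z^L=\mathbf 1$, where update $l$ raises a single coordinate $v_l$ by $\Delta_l$. Each element picks one of its own updates, independently of the other elements, picking update $l$ with probability $\Delta_l$. We output the elements in the order of the updates they picked.

\begin{lemma}\label{lem:cost}
If the algorithm stops with $i\le I$, the permutation has expected cost at most $c\cdot\val+5W/4$. In particular, if $\val\le\OPT-W/2+W/40$, its expected cost is at most $4\,\OPT-W/8$.
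\end{lemma}
\textit{Proof.}
Given that $v_l$ picks update $l$, the set of elements preceding it is distributed as $S(z^{l-1})\setminus\{v_l\}$. Since $U$ is linear in each coordinate, the expected cost is
\begin{align}
\sum_l\Delta_l\,\E\,u\bigl(S(z^{l-1})\setminus\{v_l\}\bigr)
&=\sum_l\Bigl(\Delta_lU(z^{l-1})+z^{l-1}_{v_l}\bigl(U(z^{l-1})-U(z^l)\bigr)\Bigr)\label{eq:exact}\\
&\le\sum_l\Delta_lU(z^{l-1})+W.\nonumber
\end{align}
Charge $\Delta_lU(z^{l-1})$ to $v_l$. Step 3 with index $i$ charges $v$ at most $\tau x^i_vR=c\,\omega_ix^i_v$. Buying $v$ at index $i$ charges it at most $c\,\xi_ix^i_v\le c\sum_{m\ge i}\omega_mx^m_v$, and $v$ is never charged again. So Steps 2 and 3 charge at most $c\cdot\val$ in total. Step 1 charges at most $W/4$. This proves the first statement.

For the second, use $4\le c\le5$ and $\OPT\le nW$ to bound the expected cost by $4\,\OPT+W/2-2W+W/8+5W/4$. $\Box$

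\section{Generalized Min Sum Set Cover}\label{sec:gmssc}

In GMSSC, a hyperedge $e$ is covered at the first position by which $k_e$ of its elements have appeared, and we minimize the weighted sum of the covering times. This is MSOP with the weight function~(\ref{eq:threshold}). \cite{AGY} gave a logarithmic approximation. The first constant, $485$, is due to \cite{BGK}. It was reduced to $28$ by \cite{SW}, to $12.4$ by \cite{ISZ} and to $4.642$ by \cite{BBFT}. The last authors identified $4.509$ as the limit of their approach, and \cite{BZ} reached that value.

By linearity, we need a potential only for a single hyperedge $e$ of weight $1$ and requirement $k$. We use the relaxation $\bar u(x)=1-y(x)$, where
\[
y(x)=\max\Bigl\{y\in[0,1]:\sum_{v\in e}\min\{x_v,y\}\ge ky\Bigr\}.
\]
The condition on $y$ is equivalent to the knapsack cover inequalities
\begin{equation}\label{eq:KC}
x(e\setminus A)\ge(k-|A|)\,y\qquad\text{for all }A\subseteq e.
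\end{equation}

\subsection{Preliminaries}

Let $N$ be a sum of independent Bernoulli variables with success probabilities $z_v<1$. Write
\[
p_i=\Pr[N=i],\qquad F_i=\Pr[N<i],\qquad M_i=\E(i-N)_+=F_1+\dots+F_i.
\]
By Newton's inequalities \citep{HLP}, the ratio $ip_i/p_{i-1}$ is non-increasing in $i$ wherever it is defined. In particular $(p_i)$ is log-concave. Partial sums of a log-concave sequence are log-concave, so $(F_i)$ and $(M_i)$ are too. Log-concavity of $(M_i)$ can be written as
\begin{equation}\label{eq:mrl}
M_{i-1}F_i\le M_iF_{i-1}.
\end{equation}

\begin{lemma}\label{lem:bern}
Let $j\ge1$.
\begin{enumerate}
\item[(i)] If $M_j/j\le G\le1$ and $d=M_j/(jG)$, then $F_{j+1}/G\ge d\,(2-\sqrt d)^2$.
\item[(ii)] For every integer $i\ge0$, we have $M_{j+i}/M_j\ge F_{j+i}/F_j+i/j$.
\end{enumerate}
\end{lemma}
\textit{Proof.}
(i) A superscript $v$ will indicate that the variable $v$ is omitted from the sum. We have $M_j=(1-z_v)M^v_j+z_vM^v_{j-1}$ and $F_j=(1-z_v)F^v_j+z_vF^v_{j-1}$. By~(\ref{eq:mrl}), the ratio $M_j/F_j$ is therefore non-increasing in each success probability. Now multiply all the probabilities by $t\in[0,1]$. Since $M_j=M_j^v-tz_vF_j^v$,
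\[
-\frac{d}{dt}\ln M_j=\sum_v\frac{z_vF^v_j}{M_j}=\sum_v\frac{z_v}{M^v_j/F^v_j-tz_v},
\]
which is non-decreasing in $t$. Its integral over $[0,1]$ is at most its value at $t=1$. As $M_j=j$ at $t=0$, this says that
\[
\ln\frac{j}{M_j}\ \le\ \frac{\E\bigl[N\,\one[N\le j]\bigr]}{M_j}\ =\ \frac{jF_{j+1}}{M_j}-1.
\]
Hence $F_{j+1}/G\ge d\,(1+\ln(1/d))$. Finally, with $r=1-\sqrt d$, we have $1+\ln(1/d)=1-2\ln(1-r)\ge(1+r)^2$.

(ii) The difference $M_{j+i}/M_j-F_{j+i}/F_j$ is the sum, over $l=j+1,\dots,j+i$, of
\[
F_l\Bigl(\frac1{M_j}-\frac{p_{l-1}}{F_lF_j}\Bigr).
\]
Here $F_l$ is non-decreasing and $p_{l-1}/F_l=1-F_{l-1}/F_l$ is non-increasing. So it suffices to show that the first term is at least $1/j$, which is equivalent to
\begin{equation}\label{eq:first}
F_j\,(jF_j-M_j)\ge jp_jM_{j-1}.
\end{equation}
This is clear if $j=1$ or $p_j=0$. Otherwise put $\lambda=jp_j/p_{j-1}$. Newton's inequalities give $jF_j-M_j=\sum_{l<j}lp_l\ge\lambda F_{j-1}$. Also, (\ref{eq:mrl}) rearranges to $F_jF_{j-1}\ge p_{j-1}M_{j-1}$. Together these give~(\ref{eq:first}). $\Box$

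\medskip
The potential is built from the increasing function
\[
\chi(\phi)=\Bigl(\frac{2\phi}{1+\phi}\Bigr)^2,\qquad 0\le\phi\le1.
\]
With $\sigma=2\phi/(1+\phi)$, we have
\begin{equation}\label{eq:chi}
\chi=\sigma^2\le\phi=\frac{\sigma}{2-\sigma},\qquad \chi'=\frac{8\phi}{(1+\phi)^3},\qquad\phi\chi'=\sigma^2(2-\sigma)\ge\chi.
\end{equation}
Moreover, for $\phi>0$,
\begin{equation}\label{eq:slope}
1-1/\chi'\le\min\bigl\{\sqrt\phi-\phi,\ \phi(1-\phi)\bigr\}.
\end{equation}
Indeed, with $t=\sqrt\phi+1/\sqrt\phi\ge2$, the first bound is equivalent to $(t-2)(t^2+2t-4)\ge0$. The second is equivalent to $(1-\phi)(1-4\phi+7\phi^2)\ge0$.

\subsection{A Potential for a Threshold Function}

Write $G=U(z)=\Pr[\,|S(z)\cap e|<k\,]$. If $G=0$, put $\Phi(z)=0$. Otherwise, for each $A\subseteq e$ with $j=k-|A|\ge1$, let
\[
N_A=|S(z)\cap(e\setminus A)|,\qquad M_A=\E(j-N_A)_+.
\]
Thus $M_A$ is the expected shortfall when the elements of $A$ are given for free. Since $N_A<j$ implies that $e$ is uncovered, $M_A\le jG$. So there is a unique $\phi_A\in[0,1]$ with
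\begin{equation}\label{eq:def}
\phi_A+(j-1)\chi(\phi_A)=M_A/G.
\end{equation}
We define
\[
\phi=\max_A\phi_A,\qquad\Phi_A=G\phi_A,\qquad\Phi(z)=G\phi.
\]

Equation~(\ref{eq:def}) reads $\Phi_A+4(j-1)G\Phi_A^2/(G+\Phi_A)^2=M_A$. The left side is increasing in $\Phi_A$, and it is non-increasing in $G$ for $G\ge\Phi_A$. So $\Phi_A$ is non-decreasing in $M_A$ and in $G$, and hence $\Phi$ is non-increasing in $z$.

Let $A_0=P(z)\cap e$. Then $M_{A_0}\ge G$, so $\phi\ge\phi_{A_0}\ge1/k$, and (P1) holds. Furthermore, every maximizer $A$ contains $A_0$. Indeed, suppose $v\in A_0\setminus A$. If $j=1$, then $\phi_A=0$. If $j\ge2$, then $M_{A\cup\{v\}}=M_A$, and so $\phi_{A\cup\{v\}}>\phi_A$ whenever $\phi_A>0$. It follows that, as long as $P(z)$ does not change, $\Phi$ is the maximum of the finitely many smooth functions $\Phi_A$ with $A\supseteq A_0$.

Fix a maximizer $A$. We use the notation $F_i,M_i$ for $N=N_A$, so that $M_j=M_A$, and we evaluate $\chi$, $\chi'$ and $\sigma$ at $\phi$. Let $B=A\setminus A_0$ and $b=|B|$. Let $q$ be the average of $1-z_v$ over $B$, with $q=0$ if $B$ is empty. Finally, put
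\[
\kappa=1+(j-1)\chi',\qquad\rho=j/\kappa,\qquad a=\rho F_j/G.
\]

\begin{lemma}\label{lem:max}
The following inequalities hold.
\begin{enumerate}
\item[(i)] $q\le\phi$.
\item[(ii)] $(b/j)\,a\,(1-q)\ge\rho-a$.
\item[(iii)] $a\ge\phi$.
\item[(iv)] $1-\rho\le\min\{\sqrt\phi-\phi,\ \phi(1-\phi)\}$.
\end{enumerate}
\end{lemma}
\textit{Proof.}
Let $Y=|B\setminus S(z)|$. This variable is independent of $N$ and has mean $bq$. We have $G=\E F_{j+Y}$ and $M_{A_0}=\E M_{j+Y}$. Since $\phi_{A_0}\le\phi$,
\begin{equation}\label{eq:opt}
\E M_{j+Y}-M_j\le b\chi G.
\end{equation}
Put $d=M_j/(jG)$. By~(\ref{eq:def}) we have $d\ge\chi=\sigma^2$.

(i) Assume $b\ge1$ and order $B$ arbitrarily. Let $Y_{<v}$ and $Y_{>v}$ count the elements of $B\setminus S(z)$ before and after $v$. Adding the elements of $B$ one at a time, in this order and then in the reverse order, gives
\[
\E M_{j+Y}-M_j=\sum_{v\in B}(1-z_v)\,\E F_{j+1+Y_{<v}}=\sum_{v\in B}(1-z_v)\,\E F_{j+1+Y_{>v}}.
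\]
By independence and the log-concavity of $(F_i)$,
\[
\E F_{j+1+Y_{<v}}\cdot\E F_{j+1+Y_{>v}}\ \ge\ F_{j+1}\,\E F_{j+1+Y_{<v}+Y_{>v}}\ \ge\ F_{j+1}G.
\]
Averaging the two sums and using the AM--GM inequality, we get $\E M_{j+Y}-M_j\ge bq\sqrt{F_{j+1}G}$. By~(\ref{eq:opt}) and Lemma~\ref{lem:bern}(i),
\[
q\le\frac{\chi}{\sqrt{F_{j+1}/G}}\le\frac{\sigma^2}{\sqrt d\,(2-\sqrt d)}\le\frac{\sigma}{2-\sigma}=\phi.
\]

(ii) Since $\chi G\le M_j/j$, inequality~(\ref{eq:opt}) and Lemma~\ref{lem:bern}(ii) give
\[
1+\frac bj\ \ge\ \frac{\E M_{j+Y}}{M_j}\ \ge\ \frac G{F_j}+\frac{bq}j.
\]
Multiplying by $a$ gives the claim.

(iii) If $j=1$, then $a=M_1/G=\phi$. Let $j\ge2$, and put $\psi=F_j/G$. Define $\nu\in(0,1]$ by $\nu^2=M_{j-1}/((j-1)G)$. Since $M_j=F_j+M_{j-1}$, equation~(\ref{eq:def}) becomes
\begin{equation}\label{eq:balance}
\psi=\phi+(j-1)(\sigma^2-\nu^2).
\end{equation}
Hence $j\psi=\phi+(j-1)(\sigma^2+\psi-\nu^2)$, while $\kappa\phi=\phi+(j-1)\sigma^2(2-\sigma)$ by~(\ref{eq:chi}). So $a\ge\phi$ is equivalent to
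\begin{equation}\label{eq:goal}
\psi-\nu^2\ge\sigma^2(1-\sigma).
\end{equation}
Lemma~\ref{lem:bern}(i), applied with $j-1$, gives $\psi\ge\nu^2(2-\nu)^2$. Therefore $\psi-\nu^2\ge2\nu^2(1-\nu)$. There are three cases.
\begin{itemize}
\item If $\nu^2<\sigma^2/2$, then~(\ref{eq:balance}) gives $\psi-\nu^2\ge\phi+\sigma^2-2\nu^2\ge\phi\ge\sigma^2$.
\item If $\sigma^2/2\le\nu^2\le\sigma^2$, then $2\nu^2(1-\nu)\ge\sigma^2(1-\sigma)$.
\item If $\nu>\sigma$, then $\psi<\phi$ by~(\ref{eq:balance}). So $\nu(2-\nu)\le\sqrt\phi\le(1+\phi)/2=1/(2-\sigma)$. Consequently $1-\nu\ge(1-\nu)^2\ge(1-\sigma)/(2-\sigma)\ge(1-\sigma)/2$, and again $2\nu^2(1-\nu)\ge\sigma^2(1-\sigma)$.
\end{itemize}
In each case (\ref{eq:goal}) follows.

(iv) We have $\rho\ge\min\{1,1/\chi'\}$, so this follows from~(\ref{eq:slope}). $\Box$

\begin{lemma}\label{lem:pot}
The function $\Phi$ is a potential for $(u,\bar u)$.
\end{lemma}
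\textit{Proof.}
Only (P2) remains, and it is trivial if $G=0$. Let $y=y(x)$ and
\[
\ell=\frac1{4h}+(h-1)\phi.
\]
Since $Gy\ge G-(1-y)$, it suffices to prove that $D_x\Phi_A\ge G(y-\ell)$ for every maximizer $A$. We will use the bounds
\begin{equation}\label{eq:ell}
\ell\ge\sqrt\phi-\phi,\qquad\ell=h\phi(1-\phi)+h\Bigl(\phi-\frac1{2h}\Bigr)^2\ge h\phi(1-\phi).
\end{equation}

Differentiating $\Phi_A+(j-1)G\chi(\Phi_A/G)=M_A$ gives
\[
\kappa\,D_x\Phi_A=D_xM_A+(j-1)(\phi\chi'-\chi)\,D_xG\ \ge\ D_xM_A.
\]
No element of $e\setminus A$ lies in $P(z)$, so
\[
D_xM_A=\sum_{v\in e\setminus A}x_vF_j^v\ \ge\ F_j\,x(e\setminus A).
\]
Apply~(\ref{eq:KC}) to $A$ and to $A_0$. The hypothesis of (P2) gives $x(B)\le bhq$, and so $x(e\setminus A)\ge jy+b(y-hq)_+$. Altogether,
\[
D_x\Phi_A\ge G\bigl(y-\Lambda(y)\bigr),\qquad\text{where}\quad\Lambda(y)=(1-a)y-\frac bj\,a\,(y-hq)_+.
\]
We must show that $\Lambda\le\ell$ on $[0,1]$.

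If $y\le hq$, parts (i) and (iii) of Lemma~\ref{lem:max} give $\Lambda(y)\le h\phi(1-\phi)\le\ell$. Since $\Lambda$ is linear beyond $hq$, it remains to treat $y=1$ when $hq<1$.

If $h\le1$, parts (ii) and (iv) give $\Lambda(1)\le1-\rho\le\sqrt\phi-\phi\le\ell$.

If $h>1$, put $\theta=(1-hq)/(1-q)\in(0,1]$. Parts (ii), (iii) and (iv) give
\[
\Lambda(1)\le\theta(1-\rho)+(1-\theta)(1-a)\le(1-\phi)(\theta\phi+1-\theta).
\]
Because $q\le\phi$,
\[
\theta\phi+1-\theta=\phi+(h-1)\,q\,\frac{1-\phi}{1-q}\le h\phi.
\]
So $\Lambda(1)\le h\phi(1-\phi)\le\ell$. $\Box$

\subsection{The GMSSC Algorithm}

\textit{Proof of Theorem~\ref{thm:gmssc}.}
By Lemma~\ref{lem:pot} and linearity, a threshold sum has a potential for the relaxation $\sum_ew_e(1-y_e(x))$. Finding a fractional chain of minimum value is a linear program of polynomial size, with an auxiliary variable for each $y_e(x^i)$ and each term $\min\{x^i_v,y_e(x^i)\}$. The quantity $U(z)$ is a weighted sum of tail probabilities of Bernoulli sums, so it can be computed exactly by dynamic programming. By Lemmas~\ref{lem:lp}, \ref{lem:invariant} and~\ref{lem:cost}, we obtain in polynomial time a random permutation of expected cost less than $4\,\OPT$.

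Formula~(\ref{eq:exact}) also gives the expected cost after the picks of some elements have been fixed: the coordinate of such an element simply jumps from $0$ to $1$ at the update it picked. We can therefore fix the picks one at a time without increasing the conditional expectation. $\Box$

\medskip
The proof of Lemma~\ref{lem:lp} also applies to the prefixes of a solution to the time-indexed linear program of \cite{BGK}. That program therefore has integrality gap at most $4$.

\section{Submodular and Supermodular Weight Functions}\label{sec:subsup}

For submodular $g$ alone, a $4$-approximation was given by \cite{SG}; see also \cite{ITT}. For supermodular $g$ alone, there is a $2$-approximation \citep{Pis,FLV}. Sums of the two were studied by \cite{BB} in the setting of maximization. Below, $u_r$ and $U_r$ denote the functions $u$ and $U$ associated with $g_r$.

\subsection{Two More Potentials}

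For the submodular part we use the linear inequalities of \cite{Wol}. Let
\[
\lambda_S(x)=u_1(S)-\sum_vx_v\bigl(g_1(S\cup\{v\})-g_1(S)\bigr),\qquad\bar u_1(x)=\max_{S\subseteq V}\lambda_S(x).
\]
For the supermodular part we use the Lov\'asz extension $\hat g_2(x)=\int_0^1g_2(\{v:x_v\ge t\})\,dt$. It is concave and positively homogeneous, and it can be evaluated, together with a supergradient, in polynomial time \citep{Lov}. Let $\bar u_2=g_2(V)-\hat g_2$.

\begin{lemma}\label{lem:subsup}
The functions $\bar u_1$ and $\bar u_2$ are relaxations of $u_1$ and $u_2$, with potentials $\Phi_1=U_1$ and $\Phi_2=\bar u_2$.
\end{lemma}
\textit{Proof.}
Since $1/(4h)+h\ge1$, condition (P1) implies $U/(4h)+(h-1)\Phi\ge0$. So in each case it suffices to verify (P1) and the inequality $D_x\Phi\ge U-\bar u(x)$.

By submodularity and monotonicity, $\lambda_S(\one_T)\le u_1(S\cup T)\le u_1(T)$, so $\bar u_1$ is a relaxation. Condition (P1) is trivial for $\Phi_1$. With $S=S(z)$,
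\begin{equation}\label{eq:sub}
D_xU_1(z)=\sum_{v\notin P(z)}x_v\,\E\bigl[g_1(S\cup\{v\})-g_1(S\setminus\{v\})\bigr]\ \ge\ \E\bigl[u_1(S)-\lambda_S(x)\bigr].
\end{equation}
The right side is at least $U_1(z)-\bar u_1(x)$.

The function $\bar u_2$ is convex and agrees with $u_2$ on sets. Jensen's inequality gives $\Phi_2\le U_2$. Supermodularity of $g_2$ gives $u_2(S)\le\sum_{v\notin S}u_2(V\setminus\{v\})$, and the integral formula gives $\Phi_2(z)\ge(1-z_v)\,u_2(V\setminus\{v\})$ for every $v$. Hence $U_2\le n\Phi_2$.

Let $P=P(z)$, and let $x^+$ be $x$ with its coordinates in $P$ raised to $1$. Then $z(s)=(z-s\one_P)+sx^+$. For small $s$, concavity and homogeneity give
\[
\hat g_2(z(s))\ \ge\ \hat g_2(z-s\one_P)+s\,\hat g_2(x^+)\ \ge\ \hat g_2(z)-s\,g_2(P)+s\,\hat g_2(x).
\]
So $D_x\Phi_2(z)\ge u_2(P)-\bar u_2(x)\ge U_2(z)-\bar u_2(x)$. $\Box$

\subsection{Proof of Main Result}

We have no polynomial time algorithm for evaluating $\bar u_1$. We avoid the need for one by the round-or-cut method of \cite{CFLP}. We use the following standard fact \citep{GLS}. Given a separation oracle for a polytope whose defining inequalities have polynomial encoding length, the ellipsoid method finds a point of the polytope, or shows that it is empty, in polynomial time.

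\medskip\noindent
\textit{Proof of Theorem~\ref{thm:main}.}
Let $\bar u_3$ and $\Phi_3$ be the relaxation and potential of $g_3$ from Section~\ref{sec:gmssc}. For a number $Z$, let $Q_Z$ be the polytope in the variables $x^0\le\dots\le x^I$ in $[0,1]^V$ and $a_0,\dots,a_I\in[0,W]$ given by
\[
\val\le Z,\qquad a_i+\bar u_2(x^i)+\bar u_3(x^i)\le\xi_i,\qquad\lambda_S(x^i)\le a_i\quad(0\le i\le I,\ S\subseteq V).
\]
The chain in the proof of Lemma~\ref{lem:lp} shows that $Q_Z$ is non-empty if $Z\ge\OPT-W/2$. All the constraints except those involving $\lambda_S$ can be separated in polynomial time.

Run the ellipsoid method on $Q_Z$. When it proposes a point that satisfies these easy constraints, run the rounding algorithm on that point, obtaining the estimates $R$ by sampling. Before each execution of Step 3, draw independent copies $S$ of $S(z)$ and test whether $\lambda_S(x^i)\le a_i$. If a test fails, return the violated inequality to the ellipsoid method. If no test fails, accept the run.

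Since $W/\eta$ is polynomial in $n$, polynomially many samples ensure the following with probability at least $1-2^{-n-1}$, over all the runs that we make. Every estimate is valid. Also, whenever a batch of tests is passed, $\Pr[\lambda_{S(z)}(x^i)>a_i]\le\eta/W$, and hence $\E\lambda_{S(z)}(x^i)\le a_i+\eta$. Assume that this is so.

The quantity $u_1(S)-\lambda_S(x^i)$ is non-negative. By~(\ref{eq:sub}) and~(\ref{eq:stable}), along Step 3 we therefore have
\[
D_{x^i}\Phi_1(z(s))\ \ge\ (1-n\delta)\bigl(U_1(z)-a_i-\eta\bigr)\ \ge\ U_1(z(s))-a_i-(n+1)\delta R.
\]
Adding (P2) for $\Phi_2$ and $\Phi_3$ shows that $\Phi_1+\Phi_2+\Phi_3$ satisfies the weaker hypothesis of Lemma~\ref{lem:invariant}. So every run either returns a violated inequality or stops with $i\le I$ and is accepted. If $Q_Z$ is non-empty, some run must be accepted.

Try $Z=W/40,\,2W/40,\dots$ until a run is accepted. That run has $\val\le\OPT-W/2+W/40$. By Lemma~\ref{lem:cost}, its random permutation has expected cost at most $4\,\OPT-W/8$. By Markov's inequality, the cost is at most $4\,\OPT$ with probability at least $1/(32n)$. The best of $\mathcal O(n^2)$ samples is then a $4$-approximation with probability at least $1-2^{-n-1}$. $\Box$

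\subsection{The Dual Problem}

Let $f^\#(S)=f(V)-f(V\setminus S)$. \citet[Section~6]{HHL} observe that complementing and reversing a chain turns the instance $(f,g)$ into the instance $(g^\#,f^\#)$ without changing the cost. This operation exchanges submodular and supermodular functions, and it replaces a threshold $k_e$ by $|e|-k_e+1$. We obtain the following result for the Minimum Linear Ordering Problem of \cite{ITT}.

\begin{corollary}
Theorem~\ref{thm:main} remains true if $g(S)=|S|$ and it is the cost function $f$ that has the form $g_1+g_2+g_3$.
\end{corollary}

\section{Limits of the Maximum Density Approach}\label{sec:limits}

We first show that Theorem~\ref{thm:gmssc} cannot be obtained from Theorem~\ref{thm:HHL}. We use the hard instances for maximum coverage constructed by \cite{Fei}. These have $m$ points, a parameter $K$, and sets that all have size $m/K$. For each $\varepsilon>0$, it is NP-hard to decide whether some $K$ sets cover all the points or every $K$ sets cover at most $(1-1/\mathrm e+\varepsilon)m$ of them.

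\begin{lemma}
The maximum density problem for GMSSC is NP-hard to approximate within any constant $\alpha<1+1/\mathrm e$.
\end{lemma}
\textit{Proof.}
Let $V$ be the family of sets. Each point gives a hyperedge of weight $1$ and requirement $1$, consisting of the sets that contain it. Add the hyperedge $V$, with requirement $K$ and weight $m/\mathrm e$ (rounded to a nearby rational). In the first case, some set of $K$ elements has density $(1+1/\mathrm e)m/K$.

In the second case, every $S$ with $|S|<K$ has density at most $m/K$. If $|S|\ge K$, averaging over the $K$-element subsets of $S$ shows that it covers at most $(1-1/\mathrm e+\varepsilon)m|S|/K$ points. Its density is then at most $(1+\varepsilon)m/K$. $\Box$

\medskip
For Theorem~\ref{thm:lower}, we hide a good chain in a large ground set, in the manner of \cite{SF}. Its remaining weight is inversely proportional to time, as in the hard instances of \cite{FLT}.

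\medskip\noindent
\textit{Proof of Theorem~\ref{thm:lower}.}
Fix a positive rational $\beta<\alpha$, a number $\gamma\in(0,1)$ with $\beta<(1-\gamma)\alpha$, and an integer $K\ge2$. Let $L$ be a large integer such that $4\beta L$ is an integer, and let $n=L^2$. Choose $T_1\subset\dots\subset T_K$ uniformly at random with $|T_i|=iL$. Put $r(t)=(1+t/(4\beta L))^{-1}$ and
\[
u(S)=\Bigl(\min\bigl(\{r(|S|)\}\cup\{1/i:T_i\subseteq S\}\bigr)-\frac1K\Bigr)_+,\qquad g(S)=u(\emptyset)-u(S).
\]
The chain $\emptyset,T_1,\dots,T_K,V$ shows that $\OPT\le L(2+\ln K)$.

Let $t^*=4\beta L(K-1)$, so that $r(t^*)=1/K$. Call $S$ \emph{ordinary} if $|S|\ge t^*$ or $|S\cap T_K|\le\gamma L$. A fixed set fails to be ordinary with probability at most $2^{t^*}(K/L)^{\gamma L}$, which is smaller than any inverse polynomial in $n$. If $S$ is ordinary, then $u(S)=(r(|S|)-1/K)_+$.

We claim that, on an ordinary set $S$, the density oracle may answer by adding the first element outside $S$. This is clear if $t=|S|\ge t^*$, since then all densities are zero. Otherwise, adding any element has density at least
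\[
r(t)-r(t+1)\ge\frac{r(t)^2}{4\beta L+1}.
\]
Consider any $T\supset S$. If the minimum in $u(T)$ is attained by $r(|T|)$, the density of $T$ is at most $r(t)-r(t+1)$, by convexity. If it is attained by $1/i$, the density is at most
\[
\frac{r(t)-1/i}{(1-\gamma)\,iL}\le\frac{r(t)^2}{4(1-\gamma)L}.
\]
The claim follows for large $L$.

So the answers of both oracles on ordinary sets do not depend on the $T_i$. Simulate the algorithm, giving these answers to all its queries. With probability $1-o(1)$, all the sets that it queries or outputs are ordinary, and the simulation agrees with the true run. The cost of the output is then at least
\[
\sum_{t\ge0}\bigl(r(t)-1/K\bigr)_+\ \ge\ 4\beta L(\ln K-1).
\]
Taking $K$ large and $\beta$ close to $\alpha$ completes the proof. $\Box$

\section{Future Work}\label{sec:future}

Our results settle the approximability of GMSSC with unit costs on the elements. They do not settle the version with arbitrary costs $c_v$, which \cite{HHL} also propose. The obstacle is Lemma~\ref{lem:cost}. With costs, the additive term $W$ in its proof becomes $W\max_vc_v$, and the slack in Lemma~\ref{lem:lp} no longer absorbs it. We do not know whether a ratio of $4$ is possible there.

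It would also be useful to know which other weight functions have potentials, since each new class can be added to those of Theorem~\ref{thm:main}, provided that its relaxation is tractable. Natural candidates are thresholds with unequal coefficients, $\one[\sum_{v\in S}a_v\ge k]$. A further question is whether the method extends to families $\mathcal F$ defined by precedence constraints.

\begin{thebibliography}{99}

\bibitem[Azar et~al.(2009)]{AGY}
Azar, Y., Gamzu, I., and Yin, X. (2009). Multiple intents re-ranking. In \emph{Proceedings of STOC}, 669--678.

\bibitem[Bai and Bilmes(2018)]{BB}
Bai, W. and Bilmes, J.~A. (2018). Greed is still good: maximizing monotone submodular+supermodular functions. arXiv:1801.07413.

\bibitem[Bansal et~al.(2021)]{BBFT}
Bansal, N., Batra, J., Farhadi, M., and Tetali, P. (2021). Improved approximations for min sum vertex cover and generalized min sum set cover. In \emph{Proceedings of SODA}, 998--1005.

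\bibitem[Bansal et~al.(2010)]{BGK}
Bansal, N., Gupta, A., and Krishnaswamy, R. (2010). A constant factor approximation algorithm for generalized min-sum set cover. In \emph{Proceedings of SODA}.

\bibitem[Bhangale and Zhang(2026)]{BZ}
Bhangale, A. and Zhang, Y. (2026). A 4.509-approximation algorithm for generalized min sum set cover. arXiv:2605.10031.

\bibitem[Carr et~al.(2000)]{CFLP}
Carr, R.~D., Fleischer, L., Leung, V.~J., and Phillips, C.~A. (2000). Strengthening integrality gaps for capacitated network design and covering problems. In \emph{Proceedings of SODA}.

\bibitem[Feige(1998)]{Fei}
Feige, U. (1998). A threshold of $\ln n$ for approximating set cover. \emph{Journal of the ACM}, 45(4):634--652.

\bibitem[Feige et~al.(2004)]{FLT}
Feige, U., Lov\'asz, L., and Tetali, P. (2004). Approximating min sum set cover. \emph{Algorithmica}, 40(4):219--234.

\bibitem[Fokkink et~al.(2019)]{FLV}
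Fokkink, R., Lidbetter, T., and V\'egh, L. (2019). On submodular search and machine scheduling. \emph{Mathematics of Operations Research}, 44(4):1431--1449.

\bibitem[Gr\"otschel et~al.(1988)]{GLS}
Gr\"otschel, M., Lov\'asz, L., and Schrijver, A. (1988). \emph{Geometric Algorithms and Combinatorial Optimization}. Springer.

\bibitem[Happach et~al.(2020)]{HHL}
Happach, F., Hellerstein, L., and Lidbetter, T. (2020). A general framework for approximating min sum ordering problems. arXiv:2004.05954.

\bibitem[Hardy et~al.(1952)]{HLP}
Hardy, G.~H., Littlewood, J.~E., and P\'olya, G. (1952). \emph{Inequalities}, second edition. Cambridge University Press.

\bibitem[Im et~al.(2014)]{ISZ}
Im, S., Sviridenko, M., and van der Zwaan, R. (2014). Preemptive and non-preemptive generalized min sum set cover. \emph{Mathematical Programming}, 145:377--401.

\bibitem[Iwata et~al.(2012)]{ITT}
Iwata, S., Tetali, P., and Tripathi, P. (2012). Approximating minimum linear ordering problems. In \emph{Proceedings of APPROX}, 206--217.

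\bibitem[Lov\'asz(1983)]{Lov}
Lov\'asz, L. (1983). Submodular functions and convexity. In \emph{Mathematical Programming: The State of the Art}, 235--257. Springer.

\bibitem[Pisaruk(1992)]{Pis}
Pisaruk, N. (1992). The boundaries of submodular functions. \emph{Computational Mathematics and Mathematical Physics}, 32(12):1769--1783.

\bibitem[Skutella and Williamson(2011)]{SW}
Skutella, M. and Williamson, D.~P. (2011). A note on the generalized min-sum set cover problem. \emph{Operations Research Letters}, 39(6):433--436.

\bibitem[Streeter and Golovin(2008)]{SG}
Streeter, M. and Golovin, D. (2008). An online algorithm for maximizing submodular functions. In \emph{Advances in Neural Information Processing Systems 21}, 1577--1584.

\bibitem[Svitkina and Fleischer(2011)]{SF}
Svitkina, Z. and Fleischer, L. (2011). Submodular approximation: sampling-based algorithms and lower bounds. \emph{SIAM Journal on Computing}, 40(6):1715--1737.

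\bibitem[Wolsey(1982)]{Wol}
Wolsey, L.~A. (1982). An analysis of the greedy algorithm for the submodular set covering problem. \emph{Combinatorica}, 2(4):385--393.

\end{thebibliography}

\end{document}
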